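\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{Products of Two Primes of the Form $x^2+y^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $k$, the polynomial $x^2+y^k$ is a product of exactly two primes for infinitely many positive integers $x$ and $y$. For $k\ge3$ there are $X^{1/2+1/k-o(1)}$ such pairs with $x^2+y^k\le X$.
\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

Iwaniec \cite{Iwa} proved that $n^2+1$ has at most two prime factors for infinitely many $n$. Because of the parity barrier, the sieve alone cannot show that either of the two possibilities occurs infinitely often. The same question arises for $x^2+y^k$, with $x$ and $y$ positive. Here only about $X^{1/2+1/k}$ pairs $(x,y)$ give a value up to $X$, so for large $k$ the sequence is almost as thin as $n^2+1$.

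Friedlander and Iwaniec \cite{FI} overcame the barrier for $k=4$ by showing that $x^2+y^4$ is prime infinitely often, and Xiao \cite{Xiao} extended this to $f(x,y^2)$ for binary quadratic forms $f$. Merikoski obtained primes for $k=3$ under a conjecture on Hecke eigenvalues \cite{Mer3}, and for $k=8$ under the hypothesis that exceptional characters exist \cite{Mer8}. Among other polynomials, Heath-Brown \cite{HB} treated $x^3+2y^3$, which has about $X^{2/3}$ values up to $X$, and Li \cite{Li} went somewhat below the exponent $2/3$ by shortening the range of $y$. Recently Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} found primes $n^2+h\le X$ for almost all $h\le X^{2/5}$. They note that the range $h\le X^{1/3+\varepsilon}$ suffices for products of two primes. Their exceptional set, however, may contain every perfect power.

For $k=3$ and for $k\ge5$ we have found no unconditional result in the literature which decides either possibility. We settle the case of two prime factors for all $k$. In fact the power of $y$ may be replaced by a more general polynomial. A polynomial in $\mathbb{Z}[y]$ is called \emph{intersective} if it has a root modulo every positive integer. Any polynomial with an integer root is an example.

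\begin{theorem}\label{thm1}
Let $D$ be an integer such that $-D$ is not a square, and let $g$ be an intersective polynomial of degree at least $2$. Then there are infinitely many pairs of primes $p<q$ such that
\[ pq=x^2+Dg(y)^2 \]
for some positive integers $x$ and $y$.
\end{theorem}

The choice $D=1$, $g(y)=y^k$ gives $pq=x^2+(y^2)^k$. For pure powers we can also count the solutions and prescribe the set from which the primes are taken.

\begin{theorem}\label{thm2}
Let $k\ge3$ and $D\ne0$ be integers, and let $A>0$ and $0<\varepsilon<1$. Let $N$ be sufficiently large in terms of these, put $Z=\exp((\log N)^{\varepsilon})$, and suppose that $Z\le Y\le N^{2/k}$. Let $\cP$ be a set of primes in $(N,2N]$ with
\[ |\cP|\ge N(\log N)^{-A}. \]
If $k$ is even, assume also that $-D$ is not a square and that $\leg{-D}{p}=1$ for all $p\in\cP$. Then there are at least $NY/Z$ pairs of positive integers $(x,y)$, with $y\le Y$, for which $x^2+Dy^k$ is the product of two distinct primes of $\cP$.
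\end{theorem}

For $D=1$ this has the following consequences.

\begin{corollary}
Let $k\ge3$ and $0<\varepsilon<1$.

{\rm(i)} If $X$ is sufficiently large, then at least
\[ X^{1/2+1/k}\exp\left(-(\log X)^{\varepsilon}\right) \]
pairs of positive integers $(x,y)$ make $x^2+y^k$ a product of two distinct primes and at most $X$.

{\rm(ii)} Let $\mathcal{S}$ be a set of primes with $\sum_{p\in\mathcal{S}}1/p=\infty$, all congruent to $1$ modulo $4$ if $k$ is even. Then $\mathcal{S}$ contains infinitely many pairs $p<q$ such that $pq=x^2+y^k$ with $x$ and $y$ positive.
\end{corollary}

Every pair counted in Theorem~\ref{thm2} has $x\ll N$, so the bound is best possible apart from the factor $Z=N^{o(1)}$. The condition on the Legendre symbol is necessary when $k$ is even, because a prime $p>N$ does not divide $Dy$.

Both proofs rest on one identity. Let $h$ be an integer, and suppose that positive integers $m,n_1,n_2,t$ satisfy
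\begin{equation}\label{hyp}
n_1^2+h=mp,\qquad n_2^2+h=mq,\qquad n_2=n_1+mt.
\end{equation}
Then $q=p+2n_1t+mt^2>p$, and multiplying by $p$ gives
\begin{equation}\label{id}
pq=(p+n_1t)^2+ht^2.
\end{equation}
This is Brahmagupta's identity with the common cofactor $m$ cancelled. Identities of this kind have been used to study the Liouville function at polynomial arguments; see \cite{Ter}.

Since $m$ does not occur in \eqref{id}, we do not need any particular quadratic polynomial to represent primes. It is enough that $(n^2+h)/m$ is often prime as $n$ runs through \emph{some} progression to \emph{some} modulus $m$. For Theorem~\ref{thm1} such a progression comes from Chebyshev's argument on the large prime factors of $n^2+1$, an account of which is in \cite{Hoo}. For Theorem~\ref{thm2} we start from the primes of $\cP$ and produce small roots of quadratic congruences by Weyl's inequality.

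In both cases the theorem of Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} then lets us prescribe the shape of $t$. We need it with a saving larger than any power of the logarithm. Such a bound was first proved for squares by Pintz, Steiger and Szemer\'edi \cite{PSS}. It is a known observation that this bound applies directly to the primes and yields pairs of primes differing by a square; see, for instance, \cite{Gya}.

The letters $p$ and $q$ denote primes. We write $e(\theta)=e^{2\pi i\theta}$, $\{\theta\}$ for the fractional part of $\theta$, and $\|\theta\|$ for its distance to the nearest integer. The functions $\varphi$, $\tau$ and $\omega$ have their usual meanings, and
\[ \rho_h(m)=\#\{\nu \bmod m:\ \nu^2+h\equiv0 \pmod m\}. \]

\section{Preliminary Lemmas}

For a polynomial $g$ and $L\ge1$, let $R_g(L)$ be the largest size of a subset of $[1,L]\cap\mathbb{Z}$ in which no two distinct elements differ by $g(y)$ for a positive integer $y$. By translation, the same bound holds in any block of at most $L$ consecutive integers. The first lemma is the only deep result that we use.

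\begin{lemma}[Rice]\label{rice}
Let $g$ be intersective of degree at least $2$, and let $B>0$. Then
\[ R_g(L)\ll L(\log 2L)^{-B}, \]
with an implied constant depending on $g$ and $B$ only.
\end{lemma}

\begin{proof}
The main theorem of \cite{Rice} gives $R_g(L)\ll L(\log L)^{-c\log\log\log\log L}$ for large $L$, where $c>0$ depends on the degree of $g$. The case $g(y)=y^k$, which suffices for Theorem~\ref{thm2}, is due to Balog, Pelik\'an, Pintz and Szemer\'edi \cite{BPPS}.
\end{proof}

Next we record some standard bounds for the number of roots of a quadratic congruence.

\begin{lemma}\label{roots}
Let $M\ge1$.

{\rm(i)} Uniformly for $h\ne0$,
\[ \sum_{m\le M}\rho_h(m)\ll M(\log 2M)\left(\frac{|h|}{\varphi(|h|)}\right)^3. \]

{\rm(ii)} If $-D$ is not a square, then, with implied constants depending on $D$,
\[ \rho_D(p^a)\ll1,\qquad \sum_{p\le M}\frac{\rho_D(p)\log p}{p}=\log M+O(1),\qquad \sum_{m\le M}\rho_D(m)\ll M. \]
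\end{lemma}

\begin{proof}
The function $\rho_h$ is multiplicative. Let $p^b$ be the exact power of $p$ dividing $h$. If $a\le b$, then $\rho_h(p^a)=p^{\lfloor a/2\rfloor}$. If $a>b$, then $\rho_h(p^a)=0$ for odd $b$, while for even $b$ it is at most $2p^{b/2}$, or $4p^{b/2}$ when $p=2$. This proves the first bound in (ii). It also shows that $\rho_h(m)\le 2^{\omega(m)+1}u$, where $u^2$ is the largest square dividing $\gcd(h,m)$. Hence
\[ \sum_{m\le M}\rho_h(m)\le 2\sum_{u^2\mid h}u\,\tau(u^2)\sum_{l\le M/u^2}\tau(l)\ll M(\log 2M)\sum_{u^2\mid h}\frac{\tau(u^2)}{u}. \]
The last sum is at most $\prod_{p\mid h}(1-1/p)^{-3}$, and (i) follows.

For the rest of (ii), let $\chi=\leg{-4D}{\cdot}$, a non-principal character modulo $4|D|$. If $p\nmid 2D$, then $\rho_D(p^a)=1+\chi(p)$ for all $a\ge1$. The second estimate therefore follows from Mertens' theorem and the boundedness of $\sum_{p\le M}\chi(p)(\log p)/p$. Comparing values at prime powers gives $\rho_D(m)\ll\sum_{l\mid m}\chi(l)$. The partial sums of $\chi$ are bounded, so
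\[ \sum_{m\le M}\rho_D(m)\ll\sum_{u\le M}\ \sum_{l\le M/u}\chi(l)\ll M. \qedhere \]
\end{proof}

The remaining two lemmas, also standard, are needed only for Theorem~\ref{thm2}.

\begin{lemma}\label{jacobi}
For $N,H\ge1$ we have
\[ \sum_{\substack{l\le 2N\\ l\ \mathrm{odd}}}\left|\sum_{d\le H}\leg{d}{l}\right|^2\ll (NH+H^3)\log 2H. \]
\end{lemma}

\begin{proof}
Expand the square. There are $O(H\log 2H)$ pairs $d_1,d_2\le H$ whose product is a square, and each contributes $O(N)$. For any other pair, the Jacobi symbol $\leg{d_1d_2}{l}$, extended by zero to even $l$, is a non-principal character modulo $4d_1d_2$. By the P\'olya--Vinogradov inequality \cite[Theorem 12.5]{IK}, its sum over $l$ is $O(H\log 2H)$.
\end{proof}

\begin{lemma}[Weyl, Erd\H{o}s--Tur\'an]\label{weyl}
Let $k\ge3$, let $J$ be an integer which is sufficiently large in terms of $k$, and put $C=J^{2^{k+2}}$. Suppose that the real number $\theta$ satisfies
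\begin{equation}\label{minor}
\|r\theta\|>C^{-2}\qquad(1\le r\le C).
\end{equation}
If $I\subset[0,1)$ is an interval of length at least $1/(2J)$, then $\{\theta c^k\}\in I$ for at least $C/(4J)$ positive integers $c\le C$.
\end{lemma}

\begin{proof}
Let $1\le l\le 8J$. Dirichlet's theorem gives coprime integers $a$ and $r$ with $1\le r\le C^2$ and $|rl\theta-a|\le C^{-2}$. By \eqref{minor} we have $rl>C$, so that $r>C^{1/2}$. Weyl's inequality \cite[Lemma 2.4]{Vau} states that, for every $\delta>0$,
\[ S_l:=\sum_{c\le C}e(l\theta c^k)\ll C^{1+\delta}\left(r^{-1}+C^{-1}+rC^{-k}\right)^{2^{1-k}}. \]
Taking $\delta=2^{-k-1}$, we get $S_l\ll C^{1-2^{-k-1}}=CJ^{-2}$. By the Erd\H{o}s--Tur\'an inequality \cite[Corollary 1.1]{Mon}, the number of $c$ in question differs from $|I|C$ by at most
\[ \frac{C}{8J+1}+3\sum_{l\le 8J}\frac{|S_l|}{l}\le\frac{C}{8J}+O\left(\frac{C\log J}{J^2}\right)\le\frac{C}{4J}. \qedhere \]
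\end{proof}

\section{The Large Prime Factors}

In this section $D$ and $g$ are as in Theorem~\ref{thm1}, and implied constants depend on them only. Let $K\ge10$, and let $N$ be an integer which is large in terms of $D$ and $K$. For $N<n\le 2N$ we then have $N^2/2\le n^2+D\le5N^2$. Put
\[ \cN=\{N<n\le 2N:\ n^2+D \text{ has a prime factor exceeding } KN\}. \]

We first bound $|\cN|$ from below by Chebyshev's method. Clearly
\begin{equation}\label{total}
\sum_{N<n\le 2N}\log(n^2+D)=2N\log N+O(N).
\end{equation}
By Lemma~\ref{roots}(ii), the exponent of a prime $p\le KN$ in $\prod_{N<n\le 2N}(n^2+D)$ is at most
\[ \sum_{\substack{a\ge1\\ p^a\le5N^2}}\rho_D(p^a)\left(\frac{N}{p^a}+1\right)\le\frac{N\rho_D(p)}{p}+O\left(\frac{N}{p^2}+\frac{\log N}{\log p}\right). \]
We multiply by $\log p$ and sum over $p\le KN$. By the same lemma and the bound $\pi(KN)\ll KN/\log N$, these primes contribute at most $N\log N+O(KN)$ to \eqref{total}. The primes exceeding $KN$ contribute at most $|\cN|\log(5N^2)$. Consequently
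\begin{equation}\label{cheb}
|\cN|\ge N/3
\end{equation}
once $N$ is large enough.

Since $(KN)^2>5N^2$, each $n\in\cN$ has a unique factorization
\[ n^2+D=mp,\qquad p>KN, \]
and here $m\le5N/K$. We divide $\cN$ into \emph{classes} according to the value of $m$ and the residue of $n$ modulo $m$. At most $\rho_D(m)$ classes belong to a given $m$. The members of a class have the form $\nu+mj$, where $j$ lies in a block of at most $N/m+1\le 2N/m$ consecutive integers.

Call a class \emph{free} if it has no two members $n_1<n_2$ with $n_2-n_1=m|g(y)|$ for a positive integer $y$. A free class has at most $R_g(2N/m)$ members. By Lemma~\ref{rice} with $B=2$, the union $\cN_0$ of the free classes satisfies
\[ |\cN_0|\ll N\sum_{m\le5N/K}\frac{\rho_D(m)}{m\,(\log(4N/m))^2}. \]
We split the sum into the ranges $2^{-i-1}N<m\le 2^{-i}N$, where $i\ge\lfloor\log_2(K/5)\rfloor\ge1$. By the last estimate of Lemma~\ref{roots}(ii), the $i$-th range contributes $O(i^{-2})$ to the sum. Therefore
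\begin{equation}\label{free}
|\cN_0|\ll\frac{N}{\log K},
\end{equation}
where the implied constant does not depend on $K$.

\section{The Small Roots}

In this section and the following one we work under the hypotheses of Theorem~\ref{thm2}. Implied constants may depend on $k$, $D$, $A$ and $\varepsilon$. Put $\cL=\log N$, $b=2^{k+2}$ and
\[ J=\left\lfloor Z^{1/(4b+8)}\right\rfloor,\qquad C=J^b,\qquad H=\left\lfloor\frac{Y}{C^2J^2}\right\rfloor,\qquad M=\frac NJ. \]
Then
\begin{equation}\label{sizes}
\log J\gg\cL^{\varepsilon},\qquad C^2J^4\le Z^{1/2},\qquad Z^{1/2}\le H\le N^{2/3}.
\end{equation}
In particular $J$, $C$ and $H$ exceed any fixed power of $\cL$. For positive integers $d\le H$ and $c\le C$ we write
\[ h=h(d,c)=D(dc^2)^k. \]
As $k\ge3$ and $Y^k\le N^2$, we have
\begin{equation}\label{hsize}
|h|\le|D|(HC^2)^k\le|D|N^2J^{-6}\le M^2/2.
\end{equation}

Let $\cT$ be the set of triples $(d,c,n)$, with $d\le H$, $c\le C$ and $M<n\le 2M$, for which $n^2+h(d,c)$ has a prime factor in $\cP$. By \eqref{hsize},
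\begin{equation}\label{values}
M^2/2\le n^2+h\le5M^2<N^2,
\end{equation}
so this prime factor is unique. Our aim is to show that $\cT$ contains a proportion $\gg\cL^{-A}$ of all triples in these ranges.

Call a pair $(p,d)$ with $p\in\cP$ and $d\le H$ \emph{admissible} if $\leg{-Dd^k}{p}=1$ and $-Dd^k$ is not a square. Note that $p\nmid Dd$. If $k$ is even, every pair is admissible by hypothesis. If $k$ is odd, the number of pairs satisfying the first condition is
\[ \frac{|\cP|H}{2}+\frac12\sum_{p\in\cP}\leg{-D}{p}\sum_{d\le H}\leg dp. \]
By Cauchy's inequality, Lemma~\ref{jacobi} and \eqref{sizes}, the double sum is
\[ \ll NH\cL^{1/2}\left(\frac1H+\frac HN\right)^{1/2}=o(|\cP|H). \]
For odd $k$ the second condition fails only when $-Dd$ is a square, which excludes at most $(|D|H)^{1/2}$ values of $d$. Thus, for either parity of $k$, there are at least $|\cP|H/3$ admissible pairs.

For each admissible pair we fix an integer $\nu=\nu(p,d)$ with
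\[ \nu^2\equiv-Dd^k\pmod p. \]
Call the pair \emph{good} if $\theta=\nu/p$ satisfies \eqref{minor}. If an admissible pair is not good, then $r\nu\equiv s\pmod p$ for some integers $r$ and $s$ with $1\le r\le C$ and $|s|\le 2N/C^2$. It follows that
\[ p\mid s^2+Dd^kr^2. \]
The integer on the right is non-zero, because $-Dd^k$ is not a square. By \eqref{hsize}, its absolute value is at most $4N^2C^{-4}+M^2/2<N^2$. So it has at most one prime factor exceeding $N$, and the triple $(d,r,s)$ determines $p$. The number of admissible pairs that are not good is therefore at most
\[ HC\left(\frac{4N}{C^2}+1\right)\le\frac{5NH}{C}=o(|\cP|H). \]
Hence there are at least $|\cP|H/4$ good pairs.

Let $(p,d)$ be good. The interval $I=(M/p,2M/p]$ lies in $[0,1)$ and has length at least $1/(2J)$. By Lemma~\ref{weyl}, there are at least $C/(4J)$ integers $c\le C$ for which the least positive residue $n$ of $\nu c^k$ modulo $p$ lies in $(M,2M]$. For each of these,
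\[ n^2+h(d,c)\equiv(\nu^2+Dd^k)c^{2k}\equiv0\pmod p, \]
so that $(d,c,n)\in\cT$. Since a triple in $\cT$ determines $p$, we conclude that
\begin{equation}\label{Tlower}
|\cT|\ge\frac{|\cP|H}{4}\cdot\frac{C}{4J}\ge\frac{MHC}{16\cL^A}.
\end{equation}

\section{The Number of Linked Pairs}

For $(d,c,n)\in\cT$ we write $n^2+h=mp$ with $p\in\cP$. By \eqref{values},
\begin{equation}\label{msize}
\frac{M}{4J}\le m\le\frac{5M}{J}.
\end{equation}
We divide $\cT$ into classes according to $d$, $c$, $m$ and the residue of $n$ modulo $m$. Since $|h|/\varphi(|h|)\ll\log\cL$, Lemma~\ref{roots}(i) shows that the number $W$ of classes satisfies
\begin{equation}\label{W}
W\le\sum_{d\le H}\sum_{c\le C}\sum_{m\le5M/J}\rho_{h(d,c)}(m)\ll\frac{MHC\cL^2}{J}.
\end{equation}
Within a class the integers $n$ have the form $n_0+mj$. By \eqref{msize}, $j$ lies in a block of at most $M/m+1\le5J$ consecutive integers.

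Call two members $(d,c,n_1)$ and $(d,c,n_2)$ of the same class \emph{linked} if
\begin{equation}\label{linked}
n_2-n_1=mw^k
\end{equation}
for a positive integer $w$, and let $V$ be the number of linked pairs. If we delete from $\cT$ the second member of every linked pair, no linked pair remains. Each class then has at most $R_g(5J)$ members, where $g(y)=y^k$. Hence
\[ V\ge|\cT|-W R_g(5J). \]
Lemma~\ref{rice} with $B=(A+3)/\varepsilon$, together with \eqref{sizes}, gives $R_g(5J)\ll J\cL^{-A-3}$. By \eqref{W}, the subtracted term is $O(MHC\cL^{-A-1})$. In view of \eqref{Tlower}, we obtain
\begin{equation}\label{V}
V\ge\frac{MHC}{32\cL^A}.
\end{equation}

\section{Proof and Discussion of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $K$ so large that \eqref{free} gives $|\cN_0|\le N/4$. By \eqref{cheb}, for every large $N$ some class in $\cN$ is not free. It has members $n_1<n_2$ which satisfy \eqref{hyp} with $h=D$, with $t=|g(y)|$ for a positive integer $y$, and with primes $q>p>KN$. By \eqref{id},
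\[ pq=(p+n_1t)^2+Dg(y)^2. \]
Letting $N$ tend to infinity gives infinitely many pairs $(p,q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
A linked pair satisfies \eqref{hyp} with $h=D(dc^2)^k$, $t=w^k$ and primes $p<q$ in $\cP$. Put
\[ x=p+n_1w^k,\qquad y=dc^2w^2. \]
Then $ht^2=Dy^k$, and \eqref{id} reads $pq=x^2+Dy^k$. By \eqref{msize} and \eqref{linked} we have $w^k\le4J$, and so $w^2\le J$ since $k\ge3$. Thus $y\le HC^2J\le Y$.

It remains to bound the number of linked pairs that lead to a given $(x,y)$. There are at most $CJ$ choices for $c$ and $w$, and these determine $d$ and $h$. The prime $p$ is the smaller prime factor of $x^2+Dy^k$. We then recover in turn
\[ n_1=\frac{x-p}{w^k},\qquad m=\frac{n_1^2+h}{p},\qquad n_2=n_1+mw^k. \]
By \eqref{V} and \eqref{sizes}, the number of distinct pairs $(x,y)$ is therefore at least
\[ \frac{V}{CJ}\ge\frac{NH}{32J^2\cL^A}\ge\frac{NY}{64C^2J^4\cL^A}\ge\frac{NY}{Z}. \qedhere \]
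\end{proof}

\begin{proof}[Proof of the Corollary]
For (i), apply Theorem~\ref{thm2} with $D=1$, $A=2$, $N=X^{1/2}/2$ and $Y=N^{2/k}$, taking for $\cP$ the primes $p\equiv1\pmod4$ in $(N,2N]$. The products $pq$ are then at most $X$. The constant $2^{-1-2/k}$ is absorbed because $(\log X)^\varepsilon-(\log N)^\varepsilon\to\infty$.

For (ii), the divergence of $\sum_{p\in\mathcal{S}}1/p$ implies that $|\mathcal{S}\cap(N,2N]|\ge N(\log N)^{-2}$ for infinitely many powers of two $N$. Theorem~\ref{thm2} applies to all sufficiently large ones.
\end{proof}

The proof of Theorem~\ref{thm1} uses nothing about the values of $g$ except the convergence of $\sum_i 2^{-i}R_g(2^i)$. This convergence matters because Chebyshev's argument does not locate the cofactor $m$, so that all its dyadic ranges must be handled together. Stronger forms of Lemma~\ref{rice} are now known \cite{GS,Ada}, but we have not needed them.

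The method has definite limits. It does not show that $x^2+y^k$ is prime infinitely often, and it gives no asymptotic formula. Nor does it reach $x^2+1$. That would require $t=1$ in \eqref{id}, and a set of density $1/2$ need not contain two consecutive integers.

\end{document}
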